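\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\loc}{{\rm loc}}
\newcommand{\eps}{\epsilon}
\begin{document}
\begin{center}
{\bf\Large The $1+1$ Dimensional Abelian Higgs Model Beyond Linear Order:}

\vspace{5pt}

{\bf\Large Radiation Damping and Asymptotic Stability of the Kink}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
We study the kink of the two dimensional abelian Higgs model under small finite energy
perturbations having either of its two reflection symmetries. For every coupling without a threshold
resonance in the symmetry class, we prove that the kink is asymptotically stable if the electric
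field is odd, and asymptotically stable on a hypersurface of initial data if it is even.
\end{quote}

\section{Introduction}

Gouba, Govaerts and Hounkonnou \cite{GGH} examined the static solitons of the two dimensional
abelian Higgs model in gauge invariant variables, and concluded from the linearised equations that
electric fluctuations cause no instability. Here the stability problem is solved for the full
non-linear equations, for symmetric perturbations of the soliton on the real line. When the electric
field is odd, the kink is stable and every small perturbation is radiated away. When it is even,
there is one unstable direction, the known sphaleron mode \cite{BS,PML}, which the argument of
Ref.\cite{GGH} misses. The solutions which remain near the kink then form a hypersurface, and all of
them relax to it. The main obstacle is that the kink carries bound oscillations of the gauge field,
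whose number grows without limit with the coupling. We prove that each of them radiates at second
order, for all couplings. No numerical input or genericity assumption is used.

Section \ref{S2} sets up the equations and states the result. Section \ref{S3} describes the
linearised spectrum, and Section \ref{S4} shows that its bound modes couple to radiation. The decay
estimate is derived in Section \ref{S5}, and the initial data to which it applies are found in
Section \ref{S6}. Section \ref{S7} compares the outcome with earlier work.

\section{The Equations of Motion near the Kink}
\label{S2}

After rescaling fields and coordinates, the Lagrangian density is
\[
{\mathcal L}=\tfrac12E^2+\tfrac12|D_t\phi|^2-\tfrac12|D_x\phi|^2-\tfrac12(1-|\phi|^2)^2,
\]
with $D_t=\partial_t+imA_0$, $D_x=\partial_x+ima$ and $E=\dot a-A_0'$. The Higgs mass is $2$ and the
vector mass is $m$, which equals $2e/M$ in the notation of Ref.\cite{GGH}. We write
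\[
m^2=\ell(\ell+1),\quad \ell>0,\qquad \rho=\tanh x,\qquad s={\rm sech}\,x .
\]
The kink is $\phi=\rho$, $a=A_0=0$. Put $\phi=\rho+\eta+i\chi$, $u=(\eta,\chi,a)$ and
$v=({\rm Re}\,D_t\phi,{\rm Im}\,D_t\phi,E)$. The norm of $X=(u,v)$ in $H^1\times L^2$ is denoted by
$\|X\|$, and $\langle f,g\rangle=\int f\cdot g\,dx$. Constants implied by $\lesssim$ depend on
$\ell$ only.

An infinitesimal gauge transformation changes $u$ by $G\lambda+\lambda Ju$, where
\[
G\lambda=(0,-m\rho\lambda,\lambda'),\qquad Ju=m(\chi,-\eta,0),\qquad G^*u=-m\rho\chi-a'.
\]
The operator $K=G^*G=-\partial_x^2+m^2\rho^2$ has the ground state $s^\ell$, so that $K\ge\ell$.
With $U(u)=\frac12\int\big(|D_x\phi|^2+(1-|\phi|^2)^2\big)$, the Euler--Lagrange equations are
\begin{equation}\label{EL}
\dot u=v+GA_0+A_0Ju,\qquad \dot v=-\nabla U(u)+A_0Jv,\qquad G^*v+Ju\cdot v=0,
\end{equation}
the last one being Gauss' law. They conserve the energy $\frac12\|v\|_2^2+U(u)$. Expansion gives
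\[
U(u)=U(0)+\tfrac12\langle\cH u,u\rangle-\tfrac12\|G^*u\|_2^2+\int n\,dx ,
\]
where $\cH=L\oplus{\mathcal M}$ acts on $\eta$ and on $(\chi,a)$ through
\begin{equation}\label{Hess}
L=-\partial_x^2+4-6s^2,\qquad
{\mathcal M}=-\partial_x^2+m^2-s^2\begin{pmatrix}m^2+2&2m\\2m&m^2\end{pmatrix},
\end{equation}
and
\[
n(x,u,u')=ma(\eta\chi'-\chi\eta')+\rho\eta(m^2a^2+2\eta^2+2\chi^2)
+\tfrac12(\eta^2+\chi^2)(m^2a^2+\eta^2+\chi^2).
\]
Let $N(u)$ be the gradient of $\int n$, and $N_2(u)$ its quadratic part.

Since $K$ is invertible, the implicit function theorem shows that any configuration with
$(\phi-\rho,a)$ small in $H^1\times L^2$ is brought to $G^*u=0$ by a unique small gauge
transformation. Then $a'=-m\rho\chi$, so $u$ is small in $H^1$. Unlike polar variables, this
parametrisation of the gauge orbits is regular at the zero of $\phi$. The equations become
\begin{equation}\label{sys}
\dot u=v+F_1(X),\qquad \dot v=-\cH u+F_2(X),
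\end{equation}
\begin{equation}\label{F}
F_1=GA_0+A_0Ju,\qquad F_2=-N(u)+A_0Jv,\qquad (K+m^2\rho\eta)A_0=Ju\cdot v .
\end{equation}
Here $A_0\in H^2$, and $F=(F_1,F_2)$ is a smooth map of a small ball of $H^1\times L^2$ into that
space, with $F(0)=0$ and $DF(0)=0$. Hence (\ref{sys}) is locally well posed. For $c_1=G^*u$ and
$c_2=G^*v+Ju\cdot v$, the identity $G^*\nabla U+Ju\cdot\nabla U=0$, which expresses gauge invariance,
gives $\dot c_1=c_2$ and $\dot c_2=-(K+m^2\rho\eta)c_1$. Thus the constraints $c_1=c_2=0$ propagate,
and constrained solutions of (\ref{sys}) solve (\ref{EL}).

We say that a vector function is of class $+$ (of class $-$) if its first component is odd and its
other two are even (odd). Let $\cP_\pm$ be the set of $X$ with $c_1=c_2=0$ and $u,v$ of class $\pm$.
Both sets are invariant. In $\cP_-$ one has $\phi(-x)=-\phi(x)$ and $E$ is odd. In $\cP_+$ one has
$\phi(-x)=-\overline{\phi(x)}$ and $E$ is even. For $\theta(x)>0$ put
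\[
\|X\|_\theta^2=\int\theta^2\big(|u|^2+|u'|^2+|v|^2\big)dx,\qquad \|X\|_\loc=\|X\|_{s^\gamma},
\]
where $\gamma>0$ is a small constant depending on $\ell$, fixed in Section \ref{S5}.

\medskip\noindent
{\bf Theorem.} {\it Consider $\cP_-$ with $\ell$ not an even integer, or $\cP_+$ with $\ell$ not an
odd integer. There is $\delta_0>0$ such that every solution with
$\delta=\sup_{t\ge0}\|X(t)\|\le\delta_0$ satisfies
\begin{equation}\label{main}
\int_0^\infty\|X(t)\|_\loc^4\,dt\lesssim\delta^2,\qquad \lim_{t\to\infty}\|X(t)\|_\loc=0 .
\end{equation}
{\rm (a)} All sufficiently small data in $\cP_-$ give global solutions with
$\delta\lesssim\|X(0)\|$.

\noindent
{\rm (b)} Near $X=0$ in $\cP_+$ there is a Lipschitz hypersurface through $0$ whose points give
solutions on $t\ge0$ with $\delta\lesssim\|X(0)\|$. All other sufficiently small data in $\cP_+$ give
solutions which leave the ball of radius $\delta_0$.}

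\medskip\noindent
In gauge invariant terms, (\ref{main}) and Gauss' law imply that $|\phi|\to|\tanh x|$ and $E\to0$
uniformly on bounded intervals, and that the energy in any such interval tends to that of the kink.

\section{The Linearised Spectrum}
\label{S3}

We recall the classical properties of the P\"oschl--Teller operators $P_p=-\partial_x^2-p(p+1)s^2$,
$p>-1$. The eigenvalues are $-(p-j)^2$ for integers $0\le j<p$. They are simple, with parity
$(-1)^j$. A non-zero bounded solution of $P_pf=0$, or threshold resonance, exists only for integer
$p$, and has parity $(-1)^p$. The operators $\pm\partial_x+p\rho$ intertwine $P_p$ and $P_{p-1}$.

One has $L=P_2+4$ and $K=P_\ell+m^2$. The matrix in (\ref{Hess}) has the eigenvectors $(\ell+1,m)$
and $(-\ell,m)$, along which ${\mathcal M}-m^2$ reduces to $P_{\ell+1}$ and $P_{\ell-1}$ \cite{PML}.
The condition on $\ell$ in the Theorem therefore says exactly that neither block of $\cH$ has a
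threshold resonance in the class considered.

If $K\lambda=\Omega\lambda$, the pure gauge mode $G\lambda$ solves $\cH Y=\Omega Y$. So does
\begin{equation}\label{Y}
Y[\lambda]=(0,-b/m,a),\qquad a=\lambda'+\Omega\rho\lambda,\qquad
b=\Omega\lambda'+(m^2-\Omega)\rho\lambda ,
\end{equation}
because its components along the two eigenvectors are constant multiples of
$(\Omega-\ell)(\lambda'-(\ell+1)\rho\lambda)$ and $(\Omega+\ell+1)(\lambda'+\ell\rho\lambda)$.
Moreover $a'=\rho b$, that is $G^*Y[\lambda]=0$. Let $\lambda_j$, $0\le j<\ell$, be the bound states
of $K$. Counting multiplicities, the bound states of $\cH$ are spanned by the $G\lambda_j$ and by the
modes in the Table, all of which obey $G^*Y=0$.

\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|}
\hline
Mode & Eigenvalue & Class\\
\hline\hline
$Y_*=s^{\ell+1}(0,\ell+1,m)$ & $-(\ell+1)$ & $+$\\ \hline
$(s^2,0,0)$ & $0$ & neither\\ \hline
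$Y_0=(s\rho,0,0)$ & $\omega_0^2=3$ & both\\ \hline
$Y_j=Y[\lambda_j]$, \ $1\le j<\ell$ & $\omega_j^2=m^2-(\ell-j)^2$ & $+$ for odd $j$, $-$ for even $j$\\ \hline
\end{tabular}
\end{center}

The $Y_j$, $j\ge0$, will be called internal modes. Since $\omega_1^2=3\ell-1$ and
$\omega_2^2=5\ell-4$, all $\omega_j^2$ exceed $2$, and they are distinct except that
$\omega_0=\omega_1$ at $\ell=4/3$.

The electric field of the mode $Y_*$ does not vanish at $x=0$. The function $E/\rho$, to which the
positivity argument of Ref.\cite{GGH} is applied, is then not square integrable, although the fields
are smooth. Negative directions exist on the circle as well \cite{BGKK}. For a soliton proportional
to ${\rm sn}\,y$ with modulus $k$, the variation $\chi={\rm cn}\,y$ has the same periodicity and obeys
$(-\partial_y^2+{\rm sn}''/{\rm sn})\chi=-k^2\chi$. It lowers the energy, also in the anti-periodic
case.

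We shall need one estimate on $\cH$. Let ${\mathcal B}$ consist of the internal and pure gauge bound
states in the class, and let $\langle x\rangle=(1+x^2)^{1/2}$. For all real $\tau$ and all complex
$f\in H^2$ in the class,
\begin{equation}\label{res}
\|\langle x\rangle^{-2}f\|_\infty\lesssim\langle\tau\rangle^{-1}\|(\cH-\tau^2)f\|_1
+\sum_{Y\in{\mathcal B}}|\langle f,Y\rangle| .
\end{equation}
To prove this, treat each block separately and write $\cH-\tau^2=-\partial_x^2-k^2+W$, where
$W=O(s^2)$ is real symmetric and $k\ge0$ or $k\in i\mathbb R_+$. For $g=-f''-k^2f$ one has
$f'-ikf=\int_x^\infty e^{ik(y-x)}g(y)\,dy$. Using parity for $x<0$ in the second inequality,
\begin{equation}\label{volt}
|f'-ikf|(x)\le\int_x^\infty|g|,\qquad |f(x)|\le|f(0)|+|x|\,\|g\|_1 .
\end{equation}
For real $k$ the first inequality also holds with $-k$. Hence
$k\|f\|_\infty\le\|(\cH-\tau^2)f\|_1+C\|f\|_\infty$, which gives (\ref{res}) for large $|\tau|$.

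If (\ref{res}) failed for bounded $\tau$, there would be a sequence with convergent $\tau$, left side
equal to $1$ and right side tending to $0$. Along it $g$ is bounded in $L^1$, and
$|f|+|f'|\lesssim\langle x\rangle$ by (\ref{volt}). A subsequence converges locally uniformly to a
solution $f\ne0$ of $\cH f=\tau^2f$ which grows at most linearly, is orthogonal to ${\mathcal B}$, and
satisfies $f'-ikf=O(e^{-x})$ as $x\to+\infty$. If $k^2<0$, it is a bound state with eigenvalue
$\tau^2\ge0$ orthogonal to all such states in the class. If $k=0$, it is a threshold resonance. If
$k>0$, it is bounded, and the constant ${\rm Im}(\bar f\cdot f')$ vanishes by parity. Then $f$ and
$f'$ tend to zero at $+\infty$, and $f=0$ by Gronwall's inequality. Each case is a contradiction.

\section{Radiation from the Internal Modes}
\label{S4}

Let $u_d=\sum_j(z_j+\bar z_j)Y_j$, the sum being over the internal modes of the class. By a
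{\it channel} we mean a number $\tau>0$ together with a real bounded solution of
$\cH\Psi=\tau^2\Psi$ which obeys $G^*\Psi=0$ and is orthogonal to all $Y_j$. Assign the frequencies
$\omega_j$ and $-\omega_j$ to $z_j$ and $\bar z_j$, and decompose
\begin{equation}\label{Q}
\langle N_2(u_d),\Psi\rangle=\sum_\omega Q_\omega(z)
\end{equation}
according to the total frequency $\omega$ of the monomials. We are going to find finitely many
channels whose resonant parts $Q_\tau$ have no common zero except $z=0$. This is the Fermi golden rule
condition \cite{SSW} for the present problem.

When $G^*u=0$ and $\chi=-b/m$, the first component of $N_2(u)$ is $6\rho\eta^2+S$, where
\begin{equation}\label{S}
S=-2ab'+\beta\rho a^2+(2/\beta-1)\rho b^2,\qquad \beta=m^2 .
\end{equation}
For a given internal mode put $\Omega=\omega_j^2$, $q=2\sqrt{\Omega-1}$, $\sigma=q^{-1}\sin qx$ and
\[
f=(3\rho^2+3-4\Omega)\sigma-3\rho\sigma' .
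\]
This is a non-zero odd solution of $f''=(6\rho^2-2-4\Omega)f$, so $\tau=2\omega_j$ and $\Psi=(f,0,0)$
form a channel. Let $\Gamma_j=\langle N_2(Y_j),\Psi\rangle$ be the coefficient of $z_j^2$ in it.

Consider first the Higgs mode. If $g\ne0$ is odd and $P_pg=k^2g$ with $p,k>0$, pairing this equation
with $s^p\rho^i$ shows that the moments $I_i=\int g\,s^p\rho^i$ obey
\begin{equation}\label{mom}
i(i+1+2p)I_{i+2}=\big(2i(i+p)-p^2-k^2\big)I_i-i(i-1)I_{i-2},\qquad i=1,3,5,\dots
\end{equation}
Hence $I_1\ne0$, for otherwise all moments in $\rho\in(-1,1)$ would vanish, and so would $g$. With
$g=f$, $p=2$ and $k^2=8$ we recover the known fact \cite{KMM1} that $\Gamma_0=6I_3=-6I_1\ne0$.

Now let $j\ge1$, so that $\ell>1$ and $\beta>\Omega>2$. Write $\lambda=\lambda_j$, which solves
$\lambda''=V\lambda$ with $V=\beta\rho^2-\Omega$. Substitution of (\ref{Y}) in (\ref{S}) gives
\[
S=\alpha_1\rho\lambda'^2+2(\Delta+\alpha_2\rho^2)\lambda\lambda'
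+(2\Omega\Delta\rho+\alpha_3\rho^3)\lambda^2,\qquad \Delta=\Omega^2+\Omega-\beta,
\]
\begin{align*}
\beta\alpha_1&=-\beta^2+2\beta\Omega+(2-\beta)\Omega^2,\\
\beta\alpha_2&=\beta^2+(\beta-2\beta^2)\Omega+(2\beta-2)\Omega^2,\\
\beta\alpha_3&=(2-\beta)\beta^2+4(\beta^2-\beta)\Omega+(2-3\beta-\beta^2)\Omega^2 .
\end{align*}
Using $\lambda'^2=\frac12(\lambda^2)''-V\lambda^2$ and integrating by parts in $\Gamma_j=\int fS$,
\begin{align*}
\Gamma_j&=\int\lambda^2\Big\{(\alpha_1-\Delta)f'-(\alpha_1+\alpha_2)\rho^2f'
+\big[2\Omega\Delta-(2+\Omega)\alpha_1-2\alpha_2\big]\rho f\\
&\hspace{6cm}+\big[(4-\beta)\alpha_1+2\alpha_2+\alpha_3\big]\rho^3f\Big\}\\
&=\frac\Omega\beta\int\lambda^2\Big\{(\beta+\tfrac12\Omega)T_1+(\tfrac32-2\beta)\Omega\,T_2
+\big[\beta^2-3\beta\Omega+3\Omega+(3\beta-2)\Omega^2\big]\rho f\Big\},
\end{align*}
where $T_1=(1+(2\beta-3)\rho^2)f'+(2\beta-6)\rho s^2f$ and $T_2=(1+\rho^2)f'+2\rho^3f$. In terms of
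$T_3=\rho^2(\rho\sigma-\sigma')$ one has
\[
\rho f=3T_3+(3-4\Omega)\rho\sigma,\qquad T_2=(4\Omega-6)T_3+(12\Omega-6)\rho\sigma-4\Omega\sigma' .
\]
The equation $(\lambda^2)'''=4V(\lambda^2)'+2V'\lambda^2$ implies
$\int\lambda^2(g'''-4Vg'-2V'g)=0$. The choices $g=f$ and $g=\sigma$ give
\[
\int\lambda^2T_1=0,\qquad \int\lambda^2T_3=\nu-\frac\mu\beta,\qquad\text{where}\quad
\mu=\int\lambda^2\sigma',\quad \nu=\int\lambda^2\rho\sigma .
\]
The amplitude is thus reduced to two integrals,
\begin{equation}\label{Gam}
\Gamma_j=\frac\Omega\beta\,(C_0\mu-C_1\nu),
\end{equation}
\[
C_0=(8\beta-7)\Omega^2-3\beta-3\Omega,\qquad
C_1=(12\beta-8)\Omega^3+2\beta\Omega^2+(4\beta^2-6\beta)\Omega-6\beta^2 .
\]
Clearly $C_0>0$. Furthermore
\[
2C_1-(3\Omega+2)C_0=(8\Omega-12)\beta^2-(12\Omega^2+3\Omega-6)\beta+5\Omega^3+23\Omega^2+6\Omega .
\]
The discriminant of this quadratic in $\beta$ is
$-(\Omega-2)(16\Omega^3+456\Omega^2+135\Omega+18)<0$. Therefore
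\begin{equation}\label{CC}
C_1/C_0>\tfrac32\Omega+1 .
\end{equation}

To bound $\mu/\nu$ we vary the depth of the potential while keeping $q$ and $\kappa=\ell-j$ fixed. For
$p=\kappa,\kappa+1,\dots,\ell$ let $\psi_p$ be the normalised eigenfunction of $P_p$ with eigenvalue
$-\kappa^2$, so that $\psi_\ell\propto\lambda$. With $c_p=p^2-\kappa^2$ and suitable signs,
\[
\psi_p'+p\rho\psi_p=\sqrt{c_p}\,\psi_{p-1},\qquad
-\psi_{p-1}'+p\rho\psi_{p-1}=\sqrt{c_p}\,\psi_p ,
\]
and consequently $(\psi_p\psi_{p-1})'=\sqrt{c_p}\,(\psi_{p-1}^2-\psi_p^2)$. Define $\mu_p,\nu_p$ as
above with $\psi_p$ in place of $\lambda$, and $\xi_p=2\sqrt{c_p}\int\psi_p\psi_{p-1}\sigma$. These
three relations give
\[
\xi_p=2p\nu_p-\mu_p=2p\nu_{p-1}+\mu_{p-1},\qquad \mu_{p-1}-\mu_p=\frac{2(\Omega-1)}{c_p}\,\xi_p .
\]
We show by induction that $\nu_p\ne0$ and that $y_p=\mu_p/(2\nu_p)$ lies in $[p,p+c_p]$. For
$p=\kappa$ one has $\psi_\kappa\propto s^\kappa$ and $\mu_\kappa=2\kappa\nu_\kappa$. This number is
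not zero, since the Fourier transform of $s^{2\kappa}$ is a positive multiple of
$|\Gamma(\kappa+iq/2)|^2$. If the claim holds for $p-1$, then $0<y_{p-1}+p\le c_p$ and
$\xi_p=2\nu_{p-1}(y_{p-1}+p)\ne0$. As $\Omega-c_p=\beta-p^2$, the relations above yield
\[
-\frac{2\nu_p}{\xi_p}=\frac1{y_{p-1}+p}+\frac{2(\beta-1-p^2)}{p\,c_p}
\ \ge\ \frac1{c_p}\Big(1+\frac{2(\ell-1)}p\Big).
\]
So $\nu_p\ne0$, the left side equals $1/(y_p-p)$, and the claim holds for $p$. At $p=\ell$, where
$c_\ell=\Omega-\ell$, the same inequality gives $y_\ell\le\ell+\ell c_\ell/(3\ell-2)$. Since
$c_\ell\ge2\ell-1$, with equality whenever $\ell\le2$,
\[
\tfrac34\Omega+\tfrac12-y_\ell\ \ge\ \frac{(5\ell-6)c_\ell-(\ell-2)(3\ell-2)}{4(3\ell-2)}
\ \ge\ \frac{(7\ell-2)(\ell-1)}{4(3\ell-2)}>0 .
\]
Thus $\nu\ne0$ and $\mu/\nu<\frac32\Omega+1$. Together with (\ref{Gam}) and (\ref{CC}) this proves
that {\it $\Gamma_j\ne0$ for every $j\ge1$ and every $\ell>j$}.

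One more channel is needed for the degeneracy at $\ell=4/3$ in class $+$. Take $\tau^2=12$ and
$\Psi=Y[g]=(0,-\tilde b/m,\tilde a)$, where $g\ne0$ is odd and $Kg=12g$. As $N_2(Y_0)$ and $N_2(Y_1)$
have only a first component, $Q_\tau=2\Gamma_{01}z_0z_1$, where $\Gamma_{01}$ is the integral of
$s\rho$ times the polarised form of (\ref{S}) on $Y_1$ and $\Psi$. For $Y_1$ one has
$a=s^{1/3}(1+\frac53\rho^2)$ and $b=s^{1/3}(3-\frac{35}9\rho^2)$. Hence
\[
\Gamma_{01}=\int s^{4/3}\Big[\big(\tfrac{107}9\rho^2-\tfrac{35}9\rho^4\big)\tilde a
+\big(1+\tfrac{67}{42}\rho^2-\tfrac{35}6\rho^4\big)\tilde b\Big]
=-\tfrac{1154}{21}I_1+\tfrac{14242}{27}I_3-\tfrac{3500}9I_5 ,
\]
with the moments of (\ref{mom}) for $p=4/3$ and $k^2=80/9$. That recursion gives
$I_3=I_5=-\frac97I_1$, and so $\Gamma_{01}=-\frac{1632}7I_1\ne0$.

Finally let $z\ne0$, and let $\omega_j$ be the highest frequency with $z_j\ne0$. If only one excited
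mode has this frequency, then $Q_\tau(z)=\Gamma_jz_j^2\ne0$ in the channel of that mode. Otherwise
$\ell=4/3$ and $z_0z_1\ne0$, so $Q_\tau(z)\ne0$ in the additional channel. By homogeneity,
\begin{equation}\label{FGR}
|z|^2\lesssim\sum_{\rm channels}|Q_\tau(z)| .
\end{equation}

\section{Non-linear Relaxation}
\label{S5}

Let $X\ne0$ be a solution with $\delta=\sup_{t\ge0}\|X(t)\|$ small. Fix $0<\gamma\le1/2$ such that
$128\gamma^2\le\ell$ and such that all bound states of $\cH$ and their derivatives are
$O(s^{5\gamma})$. A {\it weight} is a positive function with $|\theta'|\le4\gamma\theta$. If $\theta$
is a product of two weights, then
\begin{equation}\label{ell}
\|\theta A\|_2+\|\theta A'\|_2+\|\theta A''\|_2\lesssim\|\theta(K+m^2\rho\eta)A\|_2 .
\end{equation}
Indeed $\langle KA,\theta^2A\rangle=\langle K\theta A,\theta A\rangle-\|\theta'A\|_2^2
\ge\frac12\langle K\theta A,\theta A\rangle$, an unbounded $\theta$ being truncated first. The
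$\eta$ term is small, and the equation then controls $A''$. Each product in (\ref{F}) contains at most
one factor $u'$ or $v$, and $\|\theta f\|_\infty\lesssim\|\theta f\|_2+\|\theta f'\|_2$.
Differentiating (\ref{F}) twice and using (\ref{ell}), we get, uniformly on a small ball and for any
two weights,
\begin{equation}\label{D2F}
\|D^2F(X_1,X_2)\|_{\theta_1\theta_2}\lesssim\|X_1\|_{\theta_1}\|X_2\|_{\theta_2}.
\end{equation}
In particular
\begin{equation}\label{wen}
\|F(X)\|_\theta\lesssim\|X\|\,\|X\|_\theta,\qquad
\Big|\frac d{dt}\|X\|_\theta\Big|\lesssim\|X\|_\theta ,
\end{equation}
the second bound following from the weighted energy identity for (\ref{sys}). This identity, like
those below, concerns a linear equation with a source continuous in $H^1\times L^2$, and is justified
by density.

Let $\Pi$ be the orthogonal projection on the internal modes. Put $X_d=(u_d,v_d)=(\Pi u,\Pi v)$ and
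$X_c=(w,r)=X-X_d$. The component along $Y_*$ is left in $X_c$. Since $G^*w=0$, $w$ is orthogonal to
${\mathcal B}$. With $z_j=\langle u-iv/\omega_j,Y_j\rangle/(2\|Y_j\|_2^2)$, the function $u_d$ is that
of Section \ref{S4}. The equations read
\begin{equation}\label{wr}
\dot w=r+f_1,\qquad \dot r=-\cH w+f_2,\qquad (f_1,f_2)=(1-\Pi)F(X)=F(X_c)+R .
\end{equation}
Apply (\ref{D2F}) to $F(X)-F(X_d)-F(X_c)$ with $\theta_1=s^{-4\gamma}$ and $\theta_2=s^\gamma$.
Writing $\Lambda=|z|^2+\delta\|X_c\|_\loc$, we obtain
\begin{equation}\label{R}
\|R-(1-\Pi)F(X_d)\|_{s^{-3\gamma}}\lesssim\delta\|X_c\|_\loc,\qquad
\|R\|_{s^{-3\gamma}}+|\dot z_j-i\omega_jz_j|\lesssim\Lambda .
\end{equation}

Let $\zeta=s^\eps$, where $0<\eps\le\gamma/6$ will be chosen small before $\delta_0$ is chosen.
Constants which depend on $\eps$ are written $C_\eps$. Put $D=\|(\zeta w)'\|_2+\|s^\gamma w\|_2$, so
that
\begin{equation}\label{pt}
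|\zeta w|\lesssim\langle x\rangle^{1/2}D,\qquad |\zeta w'|\le|(\zeta w)'|+\eps|\zeta w| .
\end{equation}
For $T\ge2$ denote by $\cD$, $\cW$ and $\cZ$ the $L^2(0,T)$ norms of $D$, $\|s^\gamma w\|_2$ and
$|z|^2$. Our aim is to bound $\cN=\delta+\cD+\cZ$ uniformly in $T$.

\medskip\noindent{\it Kinetic and cubic terms.}
Let $\theta(t,x)\le1$ be a weight with $|\dot\theta|\lesssim\theta$. By (\ref{wen})--(\ref{R}),
\[
\frac d{dt}\int\theta^2w\cdot r=\|\theta r\|_2^2
+O\Big(\|X_c\|_\theta\big(\|\theta w\|_2+\|\theta w'\|_2+\delta\|X_c\|_\theta+\Lambda\big)\Big),
\]
and hence
\begin{equation}\label{equi}
\int_0^T\|X_c\|_\theta^2\,dt\lesssim\delta^2
+\int_0^T\big(\|\theta w\|_2^2+\|\theta w'\|_2^2+\Lambda^2\big)dt .
\end{equation}
The choices $\theta=s^\gamma$ and $\theta=\zeta^2$, together with (\ref{pt}), give
\begin{equation}\label{kin}
\int_0^T\|X_c\|_\loc^2\lesssim\cN^2,\qquad \int_0^T\Lambda^2\lesssim\cZ^2+\delta^2\cN^2,\qquad
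\int_0^T\|X_c\|_{\zeta^2}^2\le C_\eps\cN^2 .
\end{equation}

The Coulomb potential $A_0$ will produce cubic terms which contain $r$ and carry a weight too large for
(\ref{kin}). We control them by letting $\theta$ depend on the solution. Define
\[
\mathsf e=(|w|^2+|w'|^2+|r|^2)^{1/2},\qquad \theta_y=e^{-2\gamma|x-y|},\qquad
h(y)=\|X_c\|_{\theta_y},\qquad \cC=\int\zeta^2h\,\mathsf e^2dx .
\]
Then $|w|\lesssim h\lesssim\delta$ and $|h'|\le2\gamma h$. Since
$h^2=e^{-4\gamma|\cdot|}*\mathsf e^2$, while the logarithmic derivative of $\zeta^2h$ is at most
$3\gamma$ in modulus, Fubini's theorem and then the Cauchy--Schwarz inequality give
\begin{equation}\label{env}
\int\zeta^2h^3\lesssim\cC,\qquad \int\zeta^2h^2\mathsf e\lesssim\cC .
\end{equation}
The function $\tilde h(y)=\|X\|_{\theta_y}$ obeys $|\tilde h'|\le2\gamma\tilde h$, and
$|\partial_t\tilde h|\lesssim\tilde h$ by (\ref{wen}). Also
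$|h-\tilde h|\lesssim\delta s^{2\gamma}$. Thus (\ref{equi}) applies with
$\theta=\zeta\tilde h^{1/2}$, and with (\ref{pt}) and (\ref{kin}) it gives
\[
\int_0^T\cC\lesssim\delta^2+\cZ^2+\delta\cN^2+\int_0^T\!\!\int\zeta^2h|w|^2 .
\]
By (\ref{env}) the last spatial integral is $\lesssim\cC^{1/3}(\int\zeta^2|w|^3)^{2/3}$. As in
Ref.\cite{KMM2}, integration by parts on each half-line shows that
\[
\int\zeta^2|w|^3\lesssim\int e^{\eps|x|}|\zeta w|^3
\le\frac3\eps\int e^{\eps|x|}|\zeta w|^2|(\zeta w)'|
\lesssim\frac{\delta^{1/2}}\eps\,D\,\Big(\int\zeta^2|w|^3\Big)^{1/2},
\]
so $\int\zeta^2|w|^3\le C_\eps\delta D^2$. Young's inequality now yields
\begin{equation}\label{cub}
\int_0^T\cC\,dt\lesssim\delta^2+\cZ^2+C_\eps\delta\cN^2 .
\end{equation}

\medskip\noindent{\it The virial identity.}
Let $\varphi=\int_0^x\zeta^2$, $\Sigma=\varphi\partial_x+\frac12\varphi'$ and
$I=\langle r,\Sigma w\rangle$. Then $|\varphi|\le|x|$ and $|I|\le C_\eps\delta^2$. As $\Sigma$ is
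antisymmetric,
\[
\dot I=-\langle\cH w,\Sigma w\rangle+\langle f_2,\Sigma w\rangle+\langle r,\Sigma f_1\rangle .
\]
Writing $\cH=-\partial_x^2+W$, where $W'=O(s^2)$, one has
\[
\langle\cH w,\Sigma w\rangle=\|(\zeta w)'\|_2^2-\frac\eps2\int s^2\zeta^2|w|^2
-\frac12\int\varphi\,w\cdot W'w\ \ge\ \|(\zeta w)'\|_2^2-C\|s^\gamma w\|_2^2 .
\]
By (\ref{R}), $R$ contributes $O(\Lambda\|X_c\|_\loc)$ to $\dot I$. For the term $N(w)$ in $F(X_c)$ we
use
\[
\langle N(w),\varphi w'\rangle=\int\varphi'\Big(w'\cdot\frac{\partial n}{\partial u'}-n\Big)
-\int\varphi\,\frac{\partial n}{\partial x},
\]
where the explicit $x$ derivative acts only on $\rho$. Since $|x|s^2\lesssim\zeta^2$, it follows from
(\ref{env}) that $|\langle N(w),\Sigma w\rangle|\lesssim\int\zeta^2|w|^2\mathsf e\lesssim\cC$.

The other terms of $F(X_c)$ contain $A=(K+m^2\rho w_1)^{-1}(Jw\cdot r)$. By (\ref{ell}) with
$\theta=\theta_y^2$, one has $|A|+|A'|\lesssim h^2$ pointwise. Because $J$ is antisymmetric and
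$\varphi(GA)'=G(\varphi A')-(0,m\varphi s^2A,\varphi'A')$,
\[
\langle AJr,\Sigma w\rangle+\langle r,\Sigma(GA+AJw)\rangle
=\int\varphi A'\,(G^*r+Jw\cdot r)+O\Big(\int\zeta^2h^2\mathsf e\Big).
\]
Gauss' law localises the first integral. Indeed $G^*r=G^*v=-Ju\cdot v$, so every term of
$G^*r+Jw\cdot r$ contains $u_d$ or $v_d$, and $\|s^{-3\gamma}(G^*r+Jw\cdot r)\|_2\lesssim\Lambda$.
As $\|s^\gamma A'\|_2\lesssim\delta\|X_c\|_\loc$, this integral is $O(\Lambda\|X_c\|_\loc)$.
Integrating in time and using (\ref{kin}) and (\ref{cub}), we arrive at
\begin{equation}\label{E1}
\cD^2\lesssim C_\eps\delta^2+\cW^2+\cZ\cN+C_\eps\delta\cN^2 .
\end{equation}

\medskip\noindent{\it Local decay.}
Following the strategy of Ref.\cite{CM2}, we estimate $\cW$ by applying the linear theory to
$\zeta^3w$. Let $\|\cdot\|_*$ be the norm of $L^1_xL^2_t$, with $0\le t\le T$. It dominates the norm of
$L^2_tL^1_x$. By (\ref{pt}) the commutator $B=[\cH,\zeta^3]w$ satisfies
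\[
|B|\lesssim\eps\zeta^2|(\zeta w)'|+(\eps^2+\eps s^2)\zeta^2\langle x\rangle^{1/2}D .
\]
The Cauchy--Schwarz inequality in $x$, with (\ref{wen}), (\ref{R}) and (\ref{kin}), gives
\begin{equation}\label{src}
\|B\|_*\lesssim\eps^{1/2}\cN,\qquad \|\zeta^3F(X_c)\|_*\le C_\eps\delta\cN,\qquad
\|R\|_*\lesssim\cZ+\delta\cN .
\end{equation}
Let $\psi(t)$ vanish outside $[0,T]$ and equal $1$ on $[1,T-1]$, with $|\dot\psi|\le2$. The function
$\Phi=\psi\zeta^3w$ solves
\[
\ddot\Phi+\cH\Phi=\dot g_1+g_2,\qquad g_1=\zeta^3(\psi f_1+\dot\psi w),\qquad
g_2=\psi B+\zeta^3(\psi f_2+\dot\psi r).
\]
Take the Fourier transform in $t$ and apply (\ref{res}) at each frequency. The factor
$\langle\tau\rangle^{-1}$ absorbs the time derivative of $g_1$. By Minkowski's inequality and
Plancherel's theorem,
\[
\|s^{\gamma/2}\Phi\|_{L^2_{t,x}}\lesssim\|g_1\|_*+\|g_2\|_*
+\sum_{Y\in{\mathcal B}}\|\langle\Phi,Y\rangle\|_{L^2_t}.
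\]
Since $w$ is orthogonal to ${\mathcal B}$ and $|1-\zeta^3|\le3\eps|x|$, the sum is $O(\eps\cW)$. The
terms with $\dot\psi$ are at most $C_\eps\delta$, and $s^\gamma\le s^{\gamma/2}\zeta^3$. Therefore
\begin{equation}\label{E2}
\cW\lesssim C_\eps\delta+\cZ+(\eps^{1/2}+C_\eps\delta)\cN .
\end{equation}

\medskip\noindent{\it Damping of the internal modes.}
For one of the channels of Section \ref{S4} put $\Xi_0=\langle r+i\tau w,\zeta^3\Psi\rangle$. By
(\ref{wr}),
\[
\dot\Xi_0-i\tau\Xi_0=\langle B,\Psi\rangle+\langle f_2+i\tau f_1,\zeta^3\Psi\rangle .
\]
Denote by ``err'' any function whose $L^2(0,T)$ norm is $\lesssim(\eps^{1/2}+C_\eps\delta)\cN$. By
(\ref{R}) and (\ref{src}), everything on the right is of this kind except the contribution of
$(1-\Pi)F(X_d)$. In that contribution $\zeta^3$ may be replaced by $1$ at the cost of $O(\eps|z|^2)$,
after which $\Pi$ drops out. The term $GA_0$ drops out because $G^*\Psi=0$. What is left is
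$-\langle N_2(u_d),\Psi\rangle+O(|z|^3)$.

The terms of (\ref{Q}) obey $\dot Q_\omega=i\omega Q_\omega+O(\delta\Lambda)$. Hence
\[
\Xi=\Xi_0+\sum_{\omega\ne\tau}\frac{Q_\omega}{i(\omega-\tau)}\qquad\text{satisfies}\qquad
\dot\Xi-i\tau\Xi=-Q_\tau+{\rm err},
\]
and so
\[
\frac d{dt}\big(\Xi\,\overline{Q_\tau}\big)=-|Q_\tau|^2+{\rm err}\cdot\overline{Q_\tau}
+O(\delta\Lambda|\Xi|).
\]
Here $|\Xi|\le C_\eps(\|X_c\|_{\zeta^2}+|z|^2)$. The boundary terms are at most
$C_\eps\delta^3\le C_\eps\delta\cN^2$, and (\ref{kin}) gives
$\int_0^T|Q_\tau|^2\lesssim(\eps+C_\eps\delta)\cN^2$. By (\ref{FGR}),
\begin{equation}\label{E3}
\cZ\lesssim(\eps^{1/2}+C_\eps\delta^{1/2})\cN .
\end{equation}

\medskip
The three estimates (\ref{E1}), (\ref{E2}) and (\ref{E3}) combine into
\[
\cN^2\lesssim C_\eps\delta^2+(\eps^{1/2}+C_\eps\delta^{1/2})\cN^2 .
\]
Choosing first $\eps$ and then $\delta_0$ small, we get $\cN\lesssim\delta$ for all $T$. Since
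$\|X\|_\loc^4\lesssim|z|^4+\|X_c\|_\loc^2$, the integral bound in (\ref{main}) follows from
(\ref{kin}). The integrand has a bounded derivative by (\ref{wen}), and therefore tends to zero. This
proves (\ref{main}).

\section{Solutions Remaining near the Kink}
\label{S6}

In class $-$ the operator $\cH$ is positive definite. The conserved excess energy
$\frac12\|v\|_2^2+\frac12\langle\cH u,u\rangle+O(\|X\|^3)$ is then comparable with $\|X\|^2$ near the
origin, which proves (a).

In class $+$ we use a shooting argument of the standard type \cite{KMM2}. Normalise $Y_*$ and put
$\alpha=\sqrt{\ell+1}$ and $d_\pm=\langle v\pm\alpha u,Y_*\rangle$. Let $X_\perp$ be the part of $X$
orthogonal to $Y_*$. On such vectors
$[X_\perp]^2=\|v_\perp\|_2^2+\langle\cH u_\perp,u_\perp\rangle$ defines an equivalent norm, which the
linear flow preserves. One has
\begin{equation}\label{hyp}
\dot d_\pm=\pm\alpha d_\pm+O(\|X\|^2),\qquad d_+d_-+[X_\perp]^2+O(\|X\|^3)={\rm constant}.
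\end{equation}
Near the origin, $\cP_+$ is a smooth graph, tangent to the linear space of pairs $(u,\tilde v)$ of
class $+$ with $G^*u=G^*\tilde v=0$. Explicitly,
$v=\tilde v-G(K+m^2\rho\eta)^{-1}(Ju\cdot\tilde v)$. As coordinates on this linear space we take $d_+$
and the remaining components, denoted by $X^\flat$.

Fix $X^\flat$ of small norm $d>0$, and let $d_+(0)$ range over $[-d,d]$. As long as $|d_+|\le d$, a
continuity argument based on (\ref{hyp}) gives first $|d_-|\lesssim d$ and then $\|X\|\lesssim d$.
Hence $|d_+|$ is strictly increasing whenever it reaches $d$. The values of $d_+(0)$ for which $d_+$
leaves $[-d,d]$ upwards, and those for which it leaves downwards, thus form two disjoint, non-empty,
relatively open sets. By connectedness some value belongs to neither. For it, $\|X(t)\|\lesssim d$ at
all $t\ge0$.

Now take two solutions which stay in the ball of radius $\delta_0$. Let $\Delta_1$ be the modulus of the
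difference of their $d_+$, and let $\Delta_2$ be the norm $(d_-^2+[X_\perp]^2)^{1/2}$ of their
difference. Since $F$ has Lipschitz constant $O(\delta_0)$ on that ball,
\[
\dot\Delta_1\ge\alpha\Delta_1-C\delta_0(\Delta_1+\Delta_2),\qquad
\dot\Delta_2\le C\delta_0(\Delta_1+\Delta_2).
\]
If $\Delta_1(0)>\Delta_2(0)$, this inequality persists and $\Delta_1$ grows exponentially, which is
impossible. Hence $\Delta_1(0)\le\Delta_2(0)\lesssim\|X_1^\flat-X_2^\flat\|+\delta_0\Delta_1(0)$. The
admissible value of $d_+(0)$ is therefore unique, and is a Lipschitz function of $X^\flat$. This proves
(b).

\section{Concluding Remarks}
\label{S7}

The kink attracts all nearby configurations of $\cP_-$, and a hypersurface of those of $\cP_+$. Both
statements hold for every non-integer $\ell$, including the self-dual coupling $m=2$, and one of them
holds for each integer $\ell$. On the line, the stability asserted in Ref.\cite{GGH} is thus valid in a
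non-linear and asymptotic form for an odd electric field, while for an even one it holds only in
codimension one.

The linear spectrum in the Table is known from the study of sphalerons \cite{BS,PML}. The closest
non-linear result is that of Kowalczyk, Martel and Mu\~noz \cite{KMM1} on odd perturbations of the
$\phi^4$ kink, which is the invariant subspace $\chi=a=0$ of the present problem. It has been extended
to other scalar models \cite{KM}, to several internal modes under assumed repulsivity, non-resonance and
golden rule conditions \cite{CM1}, and to moving scalar kinks without threshold resonance (see
Ref.\cite{CLY} and the work of Kowalczyk and Martel announced there). Codimension one results for
scalar solitons are given in Refs.\cite{KMM2,LL}. With a gauge field, L\"uhrmann, Palacios, Pusateri,
Schlag and Shahshahani \cite{LPPSS} treat the degree one vortex in $2+1$ dimensions, at the self-dual
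coupling and for equivariant perturbations in weighted spaces. We know of no earlier asymptotic
stability result for the gauged kink.

The large scale virial functional and the bound on $\int\zeta^2|w|^3$ are taken from Ref.\cite{KMM2}.
Their combination with a smoothing estimate and a localised golden rule functional follows
Refs.\cite{KM,CM2}, and the damping mechanism goes back to Ref.\cite{SSW}. Two ingredients are new. The
first is the proof that $\Gamma_j\ne0$ for arbitrarily many gauge modes and all couplings, through
(\ref{Gam}) and the recursion in the depth of the potential. The second is the treatment of the
non-local, velocity dependent Coulomb terms, through Gauss' law and the solution dependent weight in
(\ref{cub}).

Our argument does not cover the excluded integer values of $\ell$, nor perturbations without symmetry.
In both cases a threshold resonance is present, and the proof of (\ref{res}) breaks down. It would be
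natural to examine these cases next, and to use the amplitudes (\ref{Gam}) to obtain rates of decay for
localised data.

\end{document}
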